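\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\title[The volume of threefolds with positive geometric genus]{On the canonical volume of algebraic threefolds with positive geometric genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\roundup}[1]{\lceil{#1}\rceil}
\newcommand{\br}[1]{\langle{#1}\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We show that a smooth projective $3$-fold of general type with positive geometric genus has canonical volume at least $\frac1{30}$, improving the bound $\frac1{75}$ of J.~A.~Chen and M.~Chen. Equality holds exactly when the canonical ring is that of a hypersurface of degree $28$ in $\bP(1,3,4,5,14)$.
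\end{abstract}
\maketitle

\section{Introduction}

The canonical volumes of varieties of general type of a fixed dimension are bounded away from zero. A basic task of explicit birational geometry is to find the smallest values and the varieties attaining them. For $3$-folds the answer depends strongly on the geometric genus $p_g$.

This paper deals with $3$-folds that have a nonzero canonical form. The smallest known example is Iano-Fletcher's general hypersurface $X_{28}\subset\bP(1,3,4,5,14)$, with $p_g=1$ and volume $\frac1{30}$ (see \cite{IF}). The work of J.~A.~Chen and M.~Chen \cite{CC08,CCIII} leaves the following problem open.

\begin{question}\label{q}
Does every smooth projective $3$-fold $V$ of general type with $p_g(V)>0$ satisfy $\vol(V)\geq\frac1{30}$?
\end{question}

The closest earlier results known to us are these:
\begin{itemize}
\item if $p_g(V)\geq2$, then $\vol(V)\geq\frac13$, by M.~Chen \cite{Chen07};
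\item if $\chi(\OO_V)\leq0$, then $\vol(V)\geq\frac1{30}$, by Chen and Chen \cite{CC08};
\item if $p_g(V)=1$, then $\vol(V)\geq\frac1{75}$, by \cite[Corollary~1.7]{CCIII};
\item if $q(V)>0$, then $\vol(V)\geq\frac38$, by Z.~Jiang \cite[Theorem~1.5]{Jiang}.
\end{itemize}
The minimum with no condition on $p_g$ is the subject of the recent paper \cite{BDY}. For Question~\ref{q}, the remaining $3$-folds are those with $p_g=1$, $q=0$ and a nonzero holomorphic $2$-form. We settle this case and determine all extremal $3$-folds.

\begin{thm}\label{main}
Let $V$ be a smooth complex projective $3$-fold of general type with $p_g(V)>0$. Then $\vol(V)\geq\frac1{30}$. Equality holds if and only if the canonical ring of $V$ is isomorphic to
$$\bC[x_1,x_3,x_4,x_5,x_{14}]/(x_{14}^2-\Phi(x_1,x_3,x_4,x_5)),$$
where $\deg x_i=i$ and $\Phi$ is homogeneous of degree $28$.
\end{thm}

A $3$-form $s$ and a $2$-form $\alpha$ define a derivation of the function field by $f's=df\wedge\alpha$. A Schwarzian derivative of $s$ then gives a $4$-canonical form $Qs^4$, where $Q$ has a pole like that of the Weierstrass $\wp$-function. Differential polynomials such as $Q''-6Q^2$ give further pluricanonical forms of low degree. When these are independent, they force the volume to exceed $\frac1{30}$. When they are not, the relation between them is a differential equation, and it leads to the same conclusion.

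Two-forms were used to bound volumes by M.~Chen and Z.~Jiang \cite{CJ}. The vector field $\alpha/s$, and a polar class built from a $2$-form and a pluricanonical form, appear in Yu's proof \cite{Yu} that the $14$-canonical map is birational when $p_g>0$. Our differential polynomials are modelled on the Rankin--Cohen brackets of modular forms \cite{Zagier}. The volume estimates rest on M.~Chen's method of lifting sections from fibers, and the basket computations follow \cite{CCI}.

\section{Preliminaries}

The ground field is $\bC$. We refer to \cite{KMM,KM} for minimal models and the Kawamata--Viehweg vanishing theorem. In this section and the next, $X$ is a minimal projective $3$-fold of general type with $q(X)=0$ and $p_g(X)>0$. Its singularities are $\bQ$-factorial and terminal, hence isolated.

\subsection{Pluricanonical forms as functions}\label{setting}\

Fix $0\neq s\in H^0(X,K_X)$ and put $K=\dv(s)$. For rational $m\geq0$, let
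$$A_m=\{f\in\bC(X)^*\mid \dv(f)+mK\geq0\}\cup\{0\},\qquad A=\bigcup_m A_m.$$
For integers $m\geq1$ we write $P_m=\dim A_m$ and $d_m=P_m-P_{m-1}$.

Let $\pi:W\to X$ be a resolution, which we replace by a higher one whenever necessary, and put $L=\pi^*K$. This is an effective, nef and big $\bQ$-divisor. If $f\in A_m$, then its polar divisor on $W$ satisfies $(f)_\infty\leq mL$.

Let $(f,g)$ be a pair of algebraically independent elements of $A$, both defining morphisms $W\to\bP^1$. We attach to it a connected component $F$ of a general fiber of $f$, the Stein factorization $F\to\Gamma$ of $g|_F$, a general fiber $C$ of $F\to\Gamma$, and the number $\xi=(L\cdot C)>0$. Both $F$ and $C$ are of general type. In particular,
\begin{equation}\label{deg}
m\xi\geq\deg(\phi|_C)\geq2\quad\text{if $\phi\in A_m$ is nonconstant on $C$.}
\end{equation}
We say that a function $\phi$ has \emph{level at most $d$ on $F$} if $(\phi|_F)_\infty\leq dL|_F$. A pair $(\lambda,\mu)$ of positive rational numbers is \emph{admissible} if $\lambda L-F$ and $\mu L|_F-C$ are numerically equivalent to effective $\bQ$-divisors. This holds, for instance, if $f\in A_\lambda$ and $g$ has level at most $\mu$ on $F$.

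\subsection{Lower bounds for the volume}\

\begin{lem}\label{surf}
Let $F\subset W$ be a smooth connected surface of general type that is a semiample divisor, and let $\sigma:F\to F_0$ be its minimal model. If $\lambda L-F$ is $\bQ$-effective, then
$$K^3\geq\frac{K_{F_0}^2}{\lambda(1+\lambda)^2}.$$
\end{lem}
\begin{proof}
By \cite[Corollary~2.3]{CCJ}, $(1+\lambda)L|_F-\sigma^*K_{F_0}$ is $\bQ$-effective. Now use $\lambda K^3\geq(L|_F)^2$.
\end{proof}

The next lemma is M.~Chen's inequality (cf. \cite{CZ}). Its first lifting step is also used in \cite[Lemma~4.2]{CJY}.

\begin{lem}\label{curve}
Let $(\lambda,\mu)$ be admissible and put $k=1+\lambda+\mu$.
\begin{enumerate}
\item $K^3\geq\xi/(\lambda\mu)$.
\item If $m$ is an integer with $(m-k)\xi>1$, then $m\xi\geq2+\roundup{(m-k)\xi}$. If $(m-k)\xi>2$, then $A_m|_C$ generates the field $\bC(C)$.
\item If $k\leq8$, then $\xi\geq\frac13$. If $k<8$, then $\xi\geq\frac4{11}$.
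\end{enumerate}
\end{lem}
\begin{proof}
Part (1) holds because $L$ is nef.

For (2), write $\lambda L\equiv F+Z$ with $Z\geq0$. We may assume that $L+Z$ has simple normal crossing support and that $F$ is general with respect to it. Write $\mu L|_F\equiv C+Z'$ with $Z'\geq0$, take $C$ general, and put $N=((m-1)L-Z)|_F$. By Kawamata--Viehweg vanishing, the maps
\begin{align*}
H^0(W,K_W+\roundup{(m-1)L-Z})&\to H^0(F,K_F+\roundup N),\\
H^0(F,K_F+\roundup{N-Z'})&\to H^0(C,K_C+\roundup{N-Z'}|_C)
\end{align*}
are surjective. The first space embeds in $H^0(X,mK)$, and $\roundup{N-Z'}|_C$ has degree at least $\roundup{(m-k)\xi}$. The last linear system is free if this degree is at least $2$, and very ample if it is at least $3$. Since the moving part of $|mK|$ has degree at most $m\xi$ on $C$, (2) follows.

Taking $m$ large in (2) gives $\xi\geq2/k$. If $k\leq8$, then $\xi\geq\frac14$. Now $m=13$ gives $\xi\geq\frac4{13}$, and then $m=12$ gives $\xi\geq\frac13$. If $k<8$, we can next take $m=11$.
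\end{proof}

\begin{lem}\label{linear}
Assume that the general fiber of $f$ is irreducible. Let $\phi\in A$ be constant on $C$, and assume that $g$ and $\phi$ have level at most $d$ on $F$. Then either one may take $\mu=d/2$, or $\phi=a(f)g+b(f)$ for rational functions $a,b$ of one variable.
\end{lem}
\begin{proof}
Both $g|_F$ and $\phi|_F$ come from $\Gamma$. Let $\mathfrak d$ be the maximum of their polar divisors on $\Gamma$. Its pullback is at most $dL|_F$, so $\mu=d/2$ works if $\deg\mathfrak d\geq2$. Otherwise $\phi|_F$ lies in the span of $1$ and $g|_F$. If this happens for general $F$, then $1,g,\phi$ are linearly dependent over $\bC(f)$.
\end{proof}

\begin{lem}\label{toric}
Let $f_1,\dots,f_n\in A$ be algebraically independent, with $n\in\{2,3\}$, and let $T\subset W$ be a general fiber of $(f_1,\dots,f_n)$. Let $\Pi\subset\mathbb R^n$ be an $n$-dimensional polytope spanned by $0$ and finitely many points $a/m$, where $a\in\mathbb Z^n_{\geq0}$ and $f_1^{a_1}\cdots f_n^{a_n}\in A_m$. Then
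$$K^3\geq n!\vol(\Pi)\,(L^{3-n}\cdot T).$$
\end{lem}
\begin{proof}
For sufficiently divisible $m$, the vertices of $m\Pi$ give monomials in $A_m$. The moving part $M\leq mL$ of the system they span is the pullback of the polarization of the toric variety of $m\Pi$. Thus $M$ is nef, $M^n\equiv n!\vol(m\Pi)T$, and $m^nL^3\geq(L^{3-n}\cdot M^n)$.
\end{proof}

\subsection{Reid's plurigenus formula}\

Reid \cite{Reid} attaches to $X$ a basket of pairs $(b,r)$ of coprime integers with $0<b\leq r/2$. Put
$$\Delta_m(b,r)=\sum_{k\geq1}\max\{mb-kr,0\}.$$
As in \cite{CCI}, taking differences in Reid's formula shows that
\begin{equation}\label{RR}
\frac{m^2}2\Big(K^3-\sum\frac{b^2}r\Big)+\frac m2\sum b-2\chi(\OO_X)+\sum\Delta_m(b,r)
\end{equation}
equals $P_2+\chi(\OO_X)$ for $m=1$, and $d_{m+1}$ for $m\geq2$. The sums run over the basket. Note that $\Delta_1=\Delta_2=0$.

\section{The Schwarzian derivative along a $2$-form}

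Let $\alpha$ be a nonzero holomorphic $2$-form on $W$. We also regard it as a form on the smooth locus $X^\circ$ of $X$. The formula
$$f's=df\wedge\alpha$$
defines a derivation of $\bC(X)$ that preserves $A$. Locally on $X^\circ$, if $\sigma$ is an equation of $K$, then $f'=\partial f/\sigma$ for a regular vector field $\partial$.

Call a component of $K$ \emph{transversal} if $\alpha$ has nonzero restriction to it. This means that $\partial$ is transversal to it at a general point. Along any other component, $\partial$ preserves the ideal of the component.

\begin{lem}\label{trans}
The divisor $K$ has a transversal component. Every transversal component $S$ satisfies $(K^2\cdot S)>0$.
\end{lem}
\begin{proof}
The canonical model $Y$ of $X$ has rational singularities, so $\bar\alpha\in H^2(W,\OO_W)$ comes from $H^2(Y,\OO_Y)$. Hence $\alpha$ restricts to zero on every divisor contracted by $W\to Y$. This gives the second assertion. The form $\alpha\wedge\bar\alpha$ is closed, semipositive and nonzero, so it pairs positively with the big divisor $L$. Thus $\alpha$ has nonzero restriction to some component of $L$, which cannot be $\pi$-exceptional.
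\end{proof}

Let $S$ be a transversal component of multiplicity $e$ in $K$. Near a general point of $S$, choose analytic coordinates $(x_1,x_2,z)$ on a polydisc with $S=\{z=0\}$ and $\partial=\partial/\partial z$. The function $t=\int_0^z\sigma\,dz$ vanishes to order $e+1$ along $S$. After changing $z$, we have
\begin{equation}\label{coord}
t=z^{e+1},\qquad x_1'=x_2'=0,\qquad t'=1.
\end{equation}

\begin{prop}\label{Q}
There is a function $Q_\alpha\in A_4$ with the following properties.
\begin{enumerate}
\item Along a transversal component, $Q_\alpha=\gamma t^{-2}(1+O(z^2))$ in the coordinates \eqref{coord}, where $\gamma\neq0$ is a constant.
\item Along a nontransversal component of multiplicity $n$ in $K$, the pole order of $Q_\alpha$ is at most $2n$.
\item The map $H^0(W,\Omega_W^2)\to A_4/A_2$, $\alpha\mapsto Q_\alpha$, is homogeneous quadratic and vanishes only at $0$.
\end{enumerate}
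\end{prop}
\begin{proof}
For a local equation $\sigma$ of $K$ on $X^\circ$, put $\ell=\sigma'/\sigma$ and
$$\Theta(\sigma)=-2\ell'-\ell^2=\frac{3(\partial\sigma)^2-2\sigma\partial^2\sigma}{\sigma^4}.$$
Let $u$ be a unit and $\nu=\partial u/u$. Replacing $\sigma$ by $u\sigma$ adds $\nu/\sigma$ to $\ell$, and therefore
$$\Theta(u\sigma)-\Theta(\sigma)=-\frac{2\partial\nu+\nu^2}{\sigma^2}.$$
So the $\Theta(\sigma)$ define a section of $\OO(4K)/\OO(2K)$ on $X^\circ$, quadratic in $\alpha$.

The sheaf $\OO_X(2K)$ is Cohen--Macaulay by \cite[Corollary~5.25]{KM}, and $X\setminus X^\circ$ is finite. Hence $H^1(X^\circ,\OO(2K))=H^1(X,\OO_X(2K))$, which is zero by Kawamata--Viehweg vanishing. Our section therefore lifts to some $Q_\alpha\in A_4$, unique modulo $A_2$.

In the coordinates \eqref{coord}, take $\sigma=z^e$. Then $\Theta(\sigma)=(1-(e+1)^{-2})t^{-2}$ and $Q_\alpha-\Theta(\sigma)=O(z^{-2e})$, which proves (1). Along a nontransversal component, $\partial\sigma/\sigma$ and $\partial^2\sigma/\sigma$ are generically regular, which proves (2). Finally, $Q_\alpha$ has a pole of order $2e+2$ along some transversal component, so $Q_\alpha\notin A_2$.
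\end{proof}

\begin{lem}\label{forms}
Let $B\subset A_4$ be a subspace that contains $1$ and every $Q_\alpha$, and whose linear system is not composed with a pencil. Let $F\subset W$ be the member of its moving part defined by a general $\phi\in B$, and put $\omega=\operatorname{Res}_F(s/\phi)$. Then $H^0(F,K_F)$ contains the direct sum of $(B|_F)\,\omega$, which has dimension $\dim B-1$, and an isomorphic image of $H^0(W,\Omega^2_W)$. Moreover, $\alpha|_F=\phi'\omega$.
\end{lem}
\begin{proof}
The surface $F$ is smooth and connected. For $f\in B$, the function $f/\phi$ has at most a simple pole along $F$ and no other poles. So $f\omega$ is holomorphic, and it is zero only if $f\in\bC\phi$.

The member of the moving part defined by $1$ contains the polar divisor of $Q_\alpha$, hence a component transversal for $\alpha$. Therefore $\int_F\alpha\wedge\bar\alpha>0$ for every $\alpha\neq0$. On the other hand, $f\omega$ is the residue of a form with logarithmic poles along $F$, so $\int_Ff\omega\wedge\bar\alpha=0$ by Stokes' theorem. This proves the first assertion. The second follows from $\phi's=d\phi\wedge\alpha$.
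\end{proof}

\begin{lem}\label{onS}
Let $S$ be a transversal component of multiplicity $1$. If two sections of $\OO_X(4K)$ have nonconstant ratio on $S$, then $K^3\geq\frac1{28}$.
\end{lem}
\begin{proof}
Let $\bar S$ be the normalization of $S$. Restricting a canonical divisor of $X$ that does not contain $S$, we get an integral $\bQ$-Cartier divisor $\bar D$ on $\bar S$. By adjunction, $2\bar D-K_{\bar S}$ is linearly equivalent to an effective divisor.

Let $\Sigma\to\bar S$ be a resolution on which the given ratio is a morphism, and let $G$ be a component of a general fiber. Since $p_g(\Sigma)>0$, the curve $G$ has genus at least $1$. The pullback $D$ of $\bar D$ is nef and big by Lemma~\ref{trans}, and $4D\equiv G+Z$ with $Z\geq0$.

Put $\eta=(D\cdot G)>0$, and let $j$ be the least integer with $(j-4)\eta>1$. By vanishing, $|K_\Sigma+\roundup{jD-Z}|$ cuts out on $G$ a complete system $|K_G+\mathfrak d|$ with $\deg\mathfrak d\geq2$. This system is free of degree at least $2$. The sections of $K_\Sigma+\roundup{jD-Z}$ push forward to sections of $(j+2)\bar D$, so $(j+2)\eta\geq2$. As $(j-5)\eta\leq1$, we get $\eta\geq\frac17$. Thus $K^3\geq D^2\geq\eta/4\geq\frac1{28}$.
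\end{proof}

\section{Threefolds with $p_g>0$ and volume at most $\frac1{30}$}

\begin{notation}\label{not1}
Let $X$ be a minimal $3$-fold of general type with $p_g(X)>0$, $q(X)=0$ and $K^3\leq\frac1{30}$. We use the notation of Subsection~\ref{setting} and put $h=h^0(W,\Omega_W^2)$.

Lemma~\ref{surf} with $\lambda=2$ would give $K^3\geq\frac1{18}$, so $2L-F$ is not $\bQ$-effective for any pencil $|F|$ on $W$. All pencils on $W$ are rational since $q(X)=0$. This has three consequences:
\begin{itemize}
\item $p_g=P_2=1$, and hence $\chi(\OO_X)=h$;
\item every nonconstant $f\in A_4$ has irreducible general fiber, that is, $\bC(f)$ is algebraically closed in $\bC(X)$;
\item if $1,f,g\in A_4$ are linearly independent, then $f$ and $g$ are algebraically independent.
\end{itemize}
Since $\frac4{11}\cdot\frac1{10}>\frac1{30}$, Lemma~\ref{curve} also shows that
\begin{equation}\label{forbidden}
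\text{none of }\ (3,\tfrac52),\ (3,3),\ (4,\tfrac94),\ (\tfrac52,4)\ \text{ is admissible}
\end{equation}
for any pair $(f,g)$.
\end{notation}

We first prove that $h=0$.

\begin{lem}\label{h1}
In the situation of Notation~\ref{not1}, we have $h\leq1$. If $h=1$, then $K$ has exactly one transversal component.
\end{lem}
\begin{proof}
Suppose that $h\geq2$. A complex quadratic form in at least two variables has a nontrivial zero, so Proposition~\ref{Q}(3) gives $P_4\geq3$. Lemma~\ref{forms} with $B=A_4$ yields $p_g(F)\geq4$. Then $K_{F_0}^2\geq4$ by Noether's inequality, and Lemma~\ref{surf} gives $K^3\geq\frac1{25}$, a contradiction.

Let $h=1$, and let $D\subset W$ be the strict transform of the union of the transversal components. We may assume that $D$ is smooth. Since $h^0(K_W+D)\leq P_2=1$ and $h^1(K_W)=1$, the residue sequence gives $h^0(K_D)\leq1$. Each component of $D$ carries a nonzero $2$-form, so $D$ is irreducible.
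\end{proof}

\begin{notation}\label{not2}
Assume in addition that $h=1$. Let $S$ be the transversal component, and let $e$ be its multiplicity. Rescale $Q_\alpha$ to a function $Q$ with
$$Q=t^{-2}(1+c_2z^2+c_3z^3+\cdots)$$
in the coordinates \eqref{coord}. The $c_j$ are holomorphic functions of $(x_1,x_2)$.

We say that $f\in A$ has \emph{type} $(w,p)$ if its polar divisor is at most $w(K-eS)+pS$. Then $f\in A_{\max\{w,p/e\}}$. Types add under multiplication, and $f'$ has type $(w+1,p+e+1)$. Put $\rho=\frac2{e+1}$ and
$$P=Q',\quad U=Q''-6Q^2,\quad E=P^2-4Q^3,\quad H=(6-\rho)E-4QU.$$
The expansions of $U$ and $E$ begin with
$$U=(\rho+1)(\rho-6)c_2z^2t^{-4}+\cdots,\qquad E=-4(\rho+1)c_2z^2t^{-6}+\cdots.$$
Together with Proposition~\ref{Q}(2), this gives the following types:
\begin{equation}\label{types}
\begin{array}{c|c|c|c}
Q&P&U&H\\ \hline
(2,2e+2)&(3,3e+3)&(4,4e+2)&(6,6e+3)
\end{array}
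\end{equation}
Nonzero elements of $\bC(Q)$ have even order in $t$, while nonzero elements of $\bC(Q)P$ have odd order in $t$. In particular $P\notin\bC(Q)$, so $Q$ and $P$ are algebraically independent.

On a general fiber $F$ of $Q$, the function $P^2$ is a linear combination of $1$, $U$ and $H$. Hence
\begin{equation}\label{level}
P\text{ has level at most }3+\tfrac3{2e}\text{ on }F.
\end{equation}
\end{notation}

\begin{prop}\label{e1}
In the situation of Notation~\ref{not2}, we have $e=1$.
\end{prop}
\begin{proof}
Suppose that $e\geq2$. Then $Q\in A_3$ and $U\in A_5$, and by \eqref{level} the pair $(3,\frac{15}4)$ is admissible for $(Q,P)$. If $U$ is nonconstant on $C$, then $\xi\geq\frac25$ by \eqref{deg}, so $K^3\geq\frac8{225}>\frac1{30}$.

Thus $U$ is constant on $C$. Lemma~\ref{linear} with $d=5$ and \eqref{forbidden} give $U=a(Q)P+b(Q)$. The two summands have orders of different parity in $t$, and $U$ has pole order less than $4$ in $t$. Hence $U=\kappa P+O(t^{-2})$ for a constant $\kappa$.

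From $E'=2PU=O(t^{-6})$ we get $E=O(t^{-5})$. Put $H_0=E-\frac45\kappa QP$. Then
$$H_0'=2PU-\tfrac45\kappa(P^2+6Q^3+QU)=\tfrac65\kappa E+O(t^{-5})=O(t^{-5}).$$
So $H_0$ has type $(6,4e+4)$ and lies in $A_6$. On $F$ it is a monic quadratic polynomial in $P$, so $P$ has level at most $3$ on $F$. Then $(3,3)$ is admissible, contrary to \eqref{forbidden}.
\end{proof}

\begin{prop}\label{P4}
In the situation of Notation~\ref{not2}, we have $P_3=1$ and $P_4=2$.
\end{prop}
\begin{proof}
Since $e=1$, we have $Q\in A_4\setminus A_3$. Suppose that some $g\in A_4$ is not in the span of $1$ and $Q$. By Lemma~\ref{onS}, $g/Q$ is constant on $S$. After subtracting a multiple of $Q$, we may assume that $g$ has type $(4,3)$.

Let $C$ and $\xi$ be attached to $(Q,g)$. We have $Q,g\in A_4$ and $Qg^2\in A_{10}$, so Lemma~\ref{toric} gives $K^3\geq(\frac1{20}+\frac1{40})\xi$. Hence $\xi\leq\frac49$. We distinguish three cases.

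\smallskip
\emph{Case 1: $P$ is nonconstant on $C$.} The divisor $\lfloor6L|_C\rfloor$ has degree at most $2$. It is therefore the polar divisor of $P|_C$, and it bounds the poles of $U|_C$. So $H=5P^2-4QU-20Q^3$ has degree $4$ on $C$, and the map $(Q,g,H)$ has degree at least $4$. By \eqref{types},
$$Q,g\in A_4,\qquad H\in A_9,\qquad Qg^2\in A_{10},\qquad g^3H\in A_{18}.$$
The triples $(Q,Qg^2,H)$, $(Qg^2,g^3H,H)$ and $(g,Qg^2,g^3H)$, together with the origin, span simplices with disjoint interiors. Lemma~\ref{toric} gives
$$K^3\geq4\big(\tfrac1{180}+\tfrac1{540}+\tfrac1{720}\big)=\tfrac{19}{540}>\tfrac1{30}.$$

\smallskip
\emph{Case 2: $P$ is constant on $C$ and $g'$ is not.} The pair $(Q,P)$ has the same curves $C$. By \eqref{level}, Lemma~\ref{linear} with $d=\frac92$, and \eqref{forbidden}, we have $g=a(Q)P+b(Q)$. Hence $g$ has even order in $z$. So $g$ has type $(4,2)$ and $g'$ has type $(5,4)$, and
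$$Q,g\in A_4,\qquad g'\in A_5,\qquad Qg\in A_6,\qquad Q(g')^2\in A_{12}.$$
The map $(Q,g,g')$ has degree at least $2$. Using the triples $(Q,Qg,Q(g')^2)$, $(g,g',Qg)$ and $(g',Qg,Q(g')^2)$, we obtain
$$K^3\geq2\big(\tfrac1{144}+\tfrac1{120}+\tfrac1{360}\big)=\tfrac{13}{360}>\tfrac1{30}.$$

\smallskip
\emph{Case 3: $P$ and $g'$ are both constant on $C$.} Apply Lemma~\ref{forms} to the span of $1,Q,g$. The resulting surface $F$ is fibered by the curves $C$. Its canonical forms $\omega$, $Q\omega$, $\phi'\omega$ are linearly independent, and their ratios are constant on $C$. So $K_F-2C$ is numerically equivalent to an effective divisor.

Let $C_0$ be the image of $C$ in the minimal model $F_0$. If $C_0^2>0$, then $(K_{F_0}\cdot C_0)\geq2C_0^2\geq2$. If $C_0^2=0$, then $(K_{F_0}\cdot C_0)\geq2$ by adjunction. Hence $K_{F_0}^2\geq4$, and Lemma~\ref{surf} gives $K^3\geq\frac1{25}$.

\smallskip
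Each case contradicts $K^3\leq\frac1{30}$.
\end{proof}

The values $\chi(\OO_X)=P_2=P_3=1$ and $P_4=2$ leave few possibilities for the basket.

\begin{lem}\label{basket}
In the situation of Notation~\ref{not2}, one of the following holds.
\begin{enumerate}
\item $d_5=0$. If $d_6\geq2$, then $d_8\leq2$, and at least one of the inequalities $d_8\geq2$, $d_9\geq1$, $d_{10}\geq2$, $d_{11}\geq1$ fails.
\item $d_5=d_6=d_7=1$, and at least one of the inequalities $d_8\geq2$, $d_9\geq1$, $d_{12}\geq3$, $d_{16}\geq3$ fails.
\end{enumerate}
\end{lem}
\begin{proof}
Formula \eqref{RR} with $m=1,2$ gives $\sum b=14$ and $K^3=\sum b^2/r-6$. Thus
\begin{equation}\label{dm}
d_{m+1}=-3m^2+7m-2+\sum\Delta_m(b,r)\qquad(m\geq2).
\end{equation}
Write each pair of the basket as a nonnegative integral combination of two consecutive vectors $(1,n)$ and $(1,n+1)$, with $n\geq2$. Let $\nu_n$ be the total coefficient of $(1,n)$, so that $\sum\nu_n=14$. The functions $\Delta_3,\Delta_4,\Delta_6$ are linear on each of these cones. Hence \eqref{dm} and $d_4=1$ give
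$$\nu_2=9,\quad\nu_3=4+d_5,\quad\sum_{n\geq4}\nu_n=1-d_5,\quad d_7=3d_5-2+2\nu_4+\nu_5.$$
So either $d_5=0$ and $\nu_4=1$, or $d_5=d_7=1$.

In the first case, exactly one pair has the form $l(1,3)+(1,4)$ with $l\geq0$. All other pairs, in either case, have the form $i(1,2)+j(1,3)$, which we denote by $[i,j]$. Summing over the pairs $[i,j]$, put
$$\Lambda=\sum\frac{ij}{2i+3j},\qquad\br{a,c}=\sum\min\{ai,cj\}.$$
For $(b,r)=[i,j]$ we have
\begin{align*}
\frac{b^2}r&=\frac i2+\frac j3-\frac{ij}{6(2i+3j)},\\
\Delta_m(b,r)&=i\Delta_m(1,2)+j\Delta_m(1,3)-\sum_{m/3<k<m/2}\min\{(m-2k)i,(3k-m)j\}.
\end{align*}

\smallskip
\emph{Case $d_5=0$.} Here $\sum j\leq4$ and $K^3=\frac1{12}-\frac\Lambda6-\frac l{12(3l+4)}$. Formula \eqref{dm} becomes
\begin{gather*}
d_6=3-\br{1,1},\qquad d_8=4-\br{1,2}-\min\{l,1\},\qquad d_9=2-\br{2,1},\\
d_{10}=4-\br{1,3},\qquad d_{11}=4-2\br{1,1}-\min\{l,2\}.
\end{gather*}
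Assume that $d_6\geq2$. If $\Lambda=0$, then $K^3>\frac1{18}$. So exactly one pair $[i,j]$ has $ij>0$.

If $d_8\geq3$, then $i=1$ and $l=0$, which gives $K^3\geq\frac1{28}$. If all four inequalities in (1) hold, then $j=1$, $i\leq2$, $l\leq1$ and $i+l\leq2$, which gives $K^3\in\{\frac1{20},\frac4{105},\frac1{28}\}$. Both conclusions contradict $K^3\leq\frac1{30}$.

\smallskip
\emph{Case $d_5=1$.} Here $\sum i=9$, $\sum j=5$ and $K^3=\frac16(1-\Lambda)$, so $\Lambda\geq\frac45$. Moreover,
\begin{gather*}
d_6=4-\br{1,1},\qquad d_8=6-\br{1,2},\qquad d_9=5-\br{2,1},\\
d_{12}=12-\br{1,4}-\br{3,1},\qquad d_{16}=19-3\br{1,1}-\br{1,6}.
\end{gather*}
Every pair satisfies
$$\frac{ij}{2i+3j}\leq\frac i{48}+\frac9{32}\min\{i,j\}.$$
For $i\geq j$ this is equivalent to $(2i-9j)^2\geq0$, and for $i<j\leq5$ the left side is at most $\frac5{17}i$. Thus $\br{1,1}\leq2$ would imply $\Lambda\leq\frac34$. Since $P\in A_6\setminus A_5$, we conclude that $d_6=1$ and $\br{1,1}=3$.

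Suppose that all four inequalities in (2) hold. Write
$$\Lambda=\tfrac35+\sum\varepsilon(i,j),\qquad\varepsilon(i,j)=\frac{ij}{2i+3j}-\frac{\min\{i,j\}}5.$$
Only pairs with $ij>0$ and $i\neq j$ contribute. Since $\br{1,2}\leq4$, at most one pair has $i>j>0$, and it has $j=1$ or $i=j+1$. Since $\br{1,6}\leq7$, it has $i\leq5$. Since $\br{2,1}\leq4$, at most one pair has $j>i>0$, and it has $i=1$ or $j=i+1$. If it is $[1,j]$, then $j\leq3$, because $\sum j=5$ and $\br{1,1}=3$.

Put $\delta=\min\{i,4j\}+\min\{3i,j\}-2\min\{i,j\}$. The inequality $d_{12}\geq3$ says that $\sum\delta\leq3$. The possible contributing pairs are:
$$\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccc|ccc}
&[j+1,j]&[3,1]&[4,1],[5,1]&[1,2],[2,3]&[3,4]&[1,3]\\ \hline
\delta&1&2&3&1&1&2\\
\varepsilon\leq&\frac3{25}&\frac2{15}&\frac{12}{65}&\frac4{65}&\frac1{15}&\frac4{55}
\end{array}$$
The pair $[3,4]$ cannot occur together with another contributing pair, since $\br{1,1}=3$. Therefore
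$$\sum\varepsilon\leq\max\big\{\tfrac3{25}+\tfrac4{55},\ \tfrac2{15}+\tfrac4{65},\ \tfrac{12}{65}\big\}<\tfrac15,$$
which contradicts $\Lambda\geq\frac45$.
\end{proof}

\begin{prop}\label{h0}
In the situation of Notation~\ref{not1}, we have $h=0$.
\end{prop}
\begin{proof}
Otherwise, by Lemma~\ref{h1}, we are in the situation of Notation~\ref{not2}. Then $e=1$, and $A_4$ is spanned by $1$ and $Q$. We have $t=z^2$ and $(z^n)'=\frac n2z^{n-2}$. Direct computation gives
\begin{align*}
P={}&-2z^{-6}-c_2z^{-4}-\tfrac12c_3z^{-3}+\tfrac12c_5z^{-1}+c_6+\cdots,\\
U={}&-10c_2z^{-6}-\tfrac{45}4c_3z^{-5}-(12c_4+6c_2^2)z^{-4}-(\tfrac{49}4c_5+12c_2c_3)z^{-3}\\
&-(12c_6+12c_2c_4+6c_3^2)z^{-2}+\cdots,\\
E={}&-8c_2z^{-10}-10c_3z^{-9}-(12c_4+11c_2^2)z^{-8}-(14c_5+23c_2c_3)z^{-7}\\
&-(16c_6+24c_2c_4+\tfrac{47}4c_3^2+4c_2^3)z^{-6}+\cdots.
\end{align*}
In general, up to polynomials in $c_2,\dots,c_{j-1}$, the coefficients of $z^{j-8}$ in $U$ and of $z^{j-12}$ in $E$ are, respectively,
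\begin{equation}\label{lin}
\tfrac14(j+2)(j-12)c_j\qquad\text{and}\qquad-2(j+2)c_j.
\end{equation}

For $m\geq1$, let $G_m$ be the space of coefficients of $z^{-m}$ in the elements of $A_m$. Then $d_m\geq\dim G_m$. Multiplication and differentiation give
$$G_mG_n\subset G_{m+n},\qquad G_m\subset G_{m+2}.$$
The functions $Q$, $U$ and $H=5E-4QU=-5c_3z^{-9}+\cdots$ show that $1\in G_4$, $c_2\in G_6$ and $c_3\in G_9$. Below, $c_3=0$ means that $c_3$ vanishes identically.

\smallskip
\emph{Case 1: $c_2$ is nonconstant.} Then $d_6,d_8,d_{10}\geq2$, so Lemma~\ref{basket}(1) applies. If $c_3\neq0$, then $d_9,d_{11}\geq1$, which that lemma excludes. If $c_3=0$, then
$$H=(9c_2^2-12c_4)z^{-8}+\cdots,\qquad U''-12QU=(156c_2^2+72c_4)z^{-8}+\cdots.$$
Both functions have type $(6,8)$. Hence $1,c_2,c_2^2\in G_8$ and $d_8\geq3$, which is also excluded.

\smallskip
From now on $c_2$ is constant. Put $g=U-5c_2P$. It has type $(4,5)$, and
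$$g=g_3z^{-5}+g_4z^{-4}+g_5z^{-3}+\cdots,$$
where $g_3=-\frac{45}4c_3$, $g_4=-12c_4-c_2^2$ and $g_5=-\frac{49}4c_5-\frac{19}2c_2c_3$.

\smallskip
\emph{Case 2: $c_2$ is constant and $c_3=0$.} Then $g\in A_4$, so $U$ is a linear combination of $P,Q,1$. Compare the coefficients of $z^{j-8}$ and use \eqref{lin}. By induction, for $j<12$ the function $c_j$ is constant, and it is zero when $j$ is odd.

Consequently the polar parts of $E,QP,Q^2,P,Q$ lie in $\bC[t^{-1}]$. The last four have pole orders $5,4,3,2$ in $t$. Subtracting a linear combination of them from $E$, we obtain a function $H_0$ of type $(6,2)$. It is a monic quadratic polynomial in $P$ over $\bC[Q]$.

So $(4,3)$ is admissible for $(Q,P)$, and $\xi\geq\frac13$ by Lemma~\ref{curve}. A general fiber of $(Q,H_0)$ is the union of two general fibers of $(Q,P)$. Since $Q\in A_4$, $H_0\in A_6$ and $Q^2H_0\in A_{10}$, Lemma~\ref{toric} gives the contradiction
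$$K^3\geq\big(\tfrac1{40}+\tfrac1{30}\big)\cdot2\xi\geq\tfrac7{180}>\tfrac1{30}.$$

\smallskip
\emph{Case 3: $c_2$ is constant and $c_3\neq0$.} Then $c_3\in G_5$, so Lemma~\ref{basket}(2) applies. In particular, $A_7$ has basis $1,Q,g,P,g'$, and
$$G_6=\bC,\qquad G_7=\bC c_3,\qquad d_9\geq1.$$
Put $M_1=4g''-35Qg$ and $M_2=9E-36c_2QP-8Qg$. Writing $*$ for unspecified constants, we have
\begin{align*}
M_1={}&(132c_4+*)z^{-8}+(245c_5+*c_3)z^{-7}\\
&+(324c_6+\tfrac{2223}4c_3^2+*c_4+*)z^{-6}+\cdots,\\
M_2={}&(-12c_4+*)z^{-8}+(-28c_5+*c_3)z^{-7}\\
&+(-48c_6+\tfrac{129}4c_3^2+*c_4+*)z^{-6}+\cdots.
\end{align*}
Both have type $(6,8)$, so $c_4\in G_8$. Subtracting a multiple of $Q^2$ from $M_1+11M_2$ gives an element of $A_7$ whose coefficient of $z^{-7}$ is $-63c_5+*c_3$. Hence
\begin{equation}\label{c5}
c_5\in\bC c_3.
\end{equation}

We claim that $c_4$ is nonconstant. Assume the contrary. By \eqref{c5}, we can subtract linear combinations of $Q^2$ and $g'$ from $M_1$ and $M_2$ to obtain functions of type $(6,6)$. This changes their coefficients of $z^{-6}$ only by constants. Since $G_6=\bC$, both $324c_6+\frac{2223}4c_3^2$ and $-48c_6+\frac{129}4c_3^2$ are constant. Thus $c_3$ is constant.

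We have also shown that $M_2$ is a linear combination of $1,Q,g,P,g',Q^2$. Compare the coefficients of $z^{j-12}$ in this relation. By \eqref{lin}, the result expresses $-2(j+2)(j-3)c_j$ as a polynomial in $c_2,\dots,c_{j-1}$. By induction, every $c_j$ is constant. Then $Q$ and $P$ depend only on $z$, which contradicts their algebraic independence. This proves the claim, and so $d_8\geq2$.

Finally,
$$40gg''-44(g')^2-75Qg^2=(-11g_4^2+20g_3g_5-75c_2g_3^2)z^{-12}+\cdots$$
has type $(10,12)$. By \eqref{c5}, the functions $g_3g_5$ and $g_3^2$ are constant multiples of $c_3^2\in G_{10}\subset G_{12}$. Hence $1,g_4,g_4^2\in G_{12}\subset G_{16}$. As $g_4$ is nonconstant, we get $d_{12},d_{16}\geq3$. All four inequalities in Lemma~\ref{basket}(2) now hold, a contradiction.
\end{proof}

When $h=0$, the bound $K^3\geq\frac1{30}$ is due to \cite{CC08}. The following argument recovers it and determines the canonical ring.

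\begin{prop}\label{ring}
In the situation of Notation~\ref{not1}, we have $K^3=\frac1{30}$, and the canonical ring of $X$ has the form stated in Theorem~\ref{main}.
\end{prop}
\begin{proof}
By Proposition~\ref{h0}, $\chi(\OO_X)=0$. Formula \eqref{RR} gives
\begin{equation}\label{chi0}
\sum b=4-d_3,\quad K^3=\sum\frac{b^2}r+d_3-2,\quad d_4=3d_3-3+\sum\Delta_3(b,r).
\end{equation}
Since $K^3>0$ and $b/r\leq\frac12$, we have $d_3\geq1$. If $d_3=1$, then some pair has $b/r>\frac13$. So $d_4\geq1$ in all cases.

Choose a nonconstant $f\in A_3$ and $g\in A_4\setminus A_3$. Then $(3,4)$ is admissible for $(f,g)$, and Lemma~\ref{curve} gives $\frac13\leq\xi\leq\frac25$.

We claim that every $\phi\in A_5$ that is constant on $C$ lies in the span of $1,f,g$. Fix a general fiber $F=\{f=c\}$. By Lemma~\ref{linear} and \eqref{forbidden}, we may subtract a linear combination of $1$ and $g$ and assume that $\phi$ vanishes on $F$. Suppose that $\phi/(f-c)$ is nonconstant, and let $F'$ be its general fiber. The pencil spanned by $\phi$ and $f-c$ shows that $5L-F-F'$ is $\bQ$-effective.

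If $\phi\in\bC(f)$, then $(\frac52,4)$ is admissible, contrary to \eqref{forbidden}. Otherwise $F\cdot F'$ is numerically a positive integral multiple of $C$, and
$$5K^3\geq(L^2\cdot F)+(L^2\cdot F')\geq\tfrac14\xi+\tfrac13(L\cdot F\cdot F')\geq\tfrac7{12}\xi\geq\tfrac7{36}.$$
This contradicts $K^3\leq\frac1{30}$ and proves the claim.

By \eqref{deg}, all elements of $A_4$ are constant on $C$. So $P_4=3$ and $d_3=d_4=1$. By \eqref{chi0}, $\sum b=3$, exactly one pair of the basket belongs to $\{(1,2),(2,5),(3,8)\}$, and the other pairs have $b/r\leq\frac13$. The possibilities with $K^3>0$ are:
$$\renewcommand{\arraystretch}{1.3}
\begin{array}{l|l}
\text{basket}&K^3\\ \hline
(3,8)&\frac18\\
(2,5),(1,r),\quad r=3,4&\frac2{15},\ \frac1{20}\\
(1,2),(2,7)&\frac1{14}\\
(1,2),(1,3),(1,r),\quad r=3,4,5&\frac16,\ \frac1{12},\ \frac1{30}
\end{array}$$
Hence $K^3=\frac1{30}$ and the basket is $\{(1,2),(1,3),(1,5)\}$. By \eqref{RR}, $X$ has the same plurigenera as the general $X_{28}$, namely
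\begin{equation}\label{hilb}
\sum_{m\geq0}P_mT^m=\frac{1+T^{14}}{(1-T)(1-T^3)(1-T^4)(1-T^5)}.
\end{equation}

In particular $P_5=4$. By the claim, some $\phi\in A_5$ is nonconstant on $C$. Then $\xi=\frac25$, and $R'=\bC[s,fs^3,gs^4,\phi s^5]$ is a polynomial ring.

Since $(14-8)\xi>2$, the space $A_{14}|_C$ generates $\bC(C)$ by Lemma~\ref{curve}. As $C$ is not rational, there is $\psi\in A_{14}$ with $\psi\notin\bC(f,g,\phi)$. The canonical ring therefore contains $R'\oplus R'\psi s^{14}$, and by \eqref{hilb} the two are equal. Completing the square in the quadratic equation of $\psi s^{14}$ over $R'$ gives the required presentation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $\vol(V)\leq\frac1{30}$. An irregular $3$-fold of general type has volume at least $\frac38$ by \cite[Theorem~1.5]{Jiang}, so $q(V)=0$. A minimal model of $V$ is then as in Notation~\ref{not1}. By Proposition~\ref{ring}, $\vol(V)=\frac1{30}$ and the canonical ring has the stated form.

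Conversely, a canonical ring of that form has Hilbert series \eqref{hilb}, which gives $\vol(V)=\frac2{3\cdot4\cdot5}=\frac1{30}$.
\end{proof}

\end{document}
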